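\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{A Scaling Law in Sparsity, Dimension, and Time\\ for the Sparsest Element in a Subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of an $s$-sparse vector in $\R^n$ from the subspace that it spans together with $k$ Gaussian vectors. Demanet and Hand showed that linear programming succeeds if $s\lesssim n/\sqrt{k\log n}$, and spectral methods have since reached $s\le n^{3/2}/(k\,\mathrm{polylog}\,n)$. We prove that for $k\le n/2$, any vector with $s\le(1/3-\eps)n$ is recovered exactly, with high probability, in time $n^{O(1+s^2k^2/n^3)}$. In particular, polynomial time suffices whenever $s=O(n^{3/2}/k)$, with no logarithmic loss and with any implied constant. A similar law holds for all $k<n-s$. Lower bounds for low-degree polynomials match both the quantity $s^2k^2/n^3$ and the fraction $1/3$. When $s$ and $k$ are at most small fractions of $n$, a single semidefinite program recovers all approximately sparse vectors stably. The proof also gives a tradeoff among dimension, distortion, and time for certifying that a random subspace is well spread, as asked for by Diakonikolas, Hopkins, Pensia, and Tiegel.

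\medskip\noindent
Keywords: sparsity, planted sparse vector, semidefinite programming, linear programming, sum of squares.
\end{abstract}

\section{Introduction}

Given a basis of a subspace $W\subset\R^n$, we would like to solve
\begin{align}
\min\|z\|_0\ \text{ such that } z\in W,\ z\ne0, \label{l0}
\end{align}
where $\|z\|_0$ counts the nonzero entries of $z$. The problem is NP-hard in general \cite{CP}. We ask how much time suffices when $W$ contains one sparse vector and is otherwise random.

\subsection{Applications}

Problem \eqref{l0} appears in dictionary learning, where the rows of an unknown sparse coefficient matrix lie in the row space of the data \cite{SWW}. It is also a limiting case of sparse principal component analysis (PCA) \cite{DH}. The companion task of certifying that a subspace has no nearly sparse element arises in the study of Euclidean sections of $\ell_1$ and in robust statistics \cite{GHR,DHPT}.

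\subsection{Recovery by Convex Programs}

We use two relaxations of \eqref{l0}. For $b\in\R^n$, the first is the linear program
\begin{align}
\min\|z\|_1\ \text{ such that } z\in W,\ \ip bz=1. \label{lp}
\end{align}
The programs of \cite{SWW,DH} take $b$ to be a coordinate vector.

The second is a sum-of-squares relaxation, with variables $w_1,\dots,w_n$ that stand for the indicator of a set of size $s$. Let $H$ be a Euclidean space and $\ell\ge1$ an integer. Consider the polynomials $p(w,z)$ that are quadratic forms in $z\in H$ and have degree at most $2\ell$ in $w$, modulo the relations $w_i^2=w_i$. A \emph{level-$\ell$ pseudo-expectation on $H$} is a linear functional $\pE$ on these polynomials such that
\begin{itemize}
\item $\pE\,q^2\ge0$ whenever $q$ is a linear form in $z$ and has degree at most $\ell$ in $w$;
\item $\pE\,(\sum_iw_i-s)p=0$ whenever $p$ has degree less than $2\ell$ in $w$.
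\end{itemize}
It is \emph{normalized} if $\pE\|z\|^2=1$. Evaluation at a unit vector and the indicator of an $s$-element set is an example. The relaxation is
\begin{align}
\min\ \pE\sum_i(1-w_i)z_i^2\ \text{ over normalized level-$\ell$ pseudo-expectations on } W, \label{sdp}
\end{align}
and its output is the matrix $X=\pE\,zz^t$. This is a semidefinite program of size $n^{O(\ell)}$. We work with real arithmetic, and we count a linear or semidefinite program as taking time polynomial in its size.

\subsection{Subspace Model}

We use the planted-random model of Demanet and Hand \cite{DH}:
\begin{align}
\text{Let}&:\ v\in\R^n\setminus\{0\},\text{ and } G\in\R^{n\times k}\text{ with i.i.d. }N(0,1)\text{ entries}\notag\\
\text{Given}&:\ \text{an arbitrary basis of } W=\mathrm{span}(v)+W_0,\text{ where } W_0=\mathrm{range}(G) \label{model}\\
\text{Find}&:\ v,\text{ up to scale.}\notag
\end{align}
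Nothing is assumed about the nonzero entries of $v$.

\subsection{Exact Recovery}

Write
\[
m=n-k,\qquad m_*=\frac{m}{\log(en/m)}.
\]
Our main result bounds the time needed to solve \eqref{model}.

\begin{theorem}\label{thm-exact}
For every $\eps>0$ there are constants $c,C>0$ and an algorithm with the following property. Let $s\le(1/3-\eps)n$ and $s<n-k$, and fix $v$ with $\|v\|_0\le s$. Given $s$ and a basis of $W$, the algorithm runs in time
\begin{align}
n^{C\ell},\qquad \ell=\left\lceil\frac{s^2k^2}{n^2\,m_*}\right\rceil, \label{law}
\end{align}
and returns a nonzero multiple of $v$ with probability at least $1-Ce^{-c(n-k)}$.
\end{theorem}

For $k\le n/2$ we have $m_*\asymp n$, so that $\ell\asymp1+s^2k^2/n^3$. Within the range of the theorem, recovery takes polynomial time in each of the following cases, whatever the implied constants:
\begin{alignat*}{2}
k&\lesssim\sqrt n &\quad&\text{and}\quad s\le(1/3-\eps)n,\\
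\sqrt n\lesssim k&\le n/2 &&\text{and}\quad s\lesssim n^{3/2}/k,\\
k&\ge n/2 &&\text{and}\quad s\lesssim\sqrt{m_*}.
\end{alignat*}
The middle line exceeds the scaling law of \cite{DH} by a factor of $\sqrt{(n/k)\log n}$.

\subsection{Stable Recovery by a Single Program}

If $s$ and $k$ are at most small fractions of $n$, then \eqref{sdp} suffices by itself. It tolerates approximate sparsity, and $v$ may be chosen after $G$ is drawn. Let $v_{[s]}$ be a best $s$-term approximation of $v$.

\begin{theorem}\label{thm-stable}
There is a universal constant $c>0$ such that the following holds for large $n$. Suppose that $2\le s\le cn$, $k\le cn$, and
\[
s\le c\,\frac{\sqrt\ell\,n^{3/2}}{k}.
\]
With probability at least $1-e^{-cn}$, for all unit vectors $v\in\R^n$ simultaneously, every minimizer of \eqref{sdp} satisfies
\[
\|X-vv^t\|_F\le7\,\|v-v_{[s]}\|_2.
\]
\end{theorem}

Thus $X=vv^t$ when $v$ is $s$-sparse. For even $s$ we have $\|v-v_{[s]}\|_2\le\|v-v_{[s/2]}\|_1/\sqrt{s/2}$. The error therefore has the factor $1/\sqrt s$ familiar from compressed sensing, which the stability bound of \cite{DH} does not attain.

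\subsection{Certifying That There Is No Sparse Vector}

Both results rest on a statement about the random part of the subspace. Set
\[
\rho=s/n,\qquad \beta(\rho)=\rho+\sqrt{2\rho(1-\rho)}.
\]
On $[0,1/3]$ the function $\beta$ increases from $0$ to $1$. This is the source of the fraction $1/3$.

\begin{theorem}\label{thm-cert}
For every $\eps>0$ there is $\delta>0$ such that the following holds for large $n$. Suppose that $2\le s\le n/3$, $k\le\delta n$, and $sk\le\delta\sqrt\ell\,n^{3/2}$. With probability at least $1-e^{-\delta n}$, every level-$\ell$ pseudo-expectation on $W_0$ satisfies
\[
\pE\sum_iw_iz_i^2\le(\beta(\rho)+\eps)\,\pE\|z\|^2.
\]
\end{theorem}

The \emph{distortion} of $W_0$ is the maximum of $\sqrt n\|z\|_2/\|z\|_1$ over nonzero $z\in W_0$. Maximizing $\pE\sum_iw_iz_i^2$ over normalized $\pE$ is a semidefinite program. If its value is at most $1/4$, then every $z\in W_0$ obeys $\frac34\|z\|_2^2\le\|z-z_{[s]}\|_2^2\le\|z\|_1^2/s$. Take $s=\lfloor c\min(n,\sqrt\ell\,n^{3/2}/k)\rfloor$. For $k\le cn$, it follows that with high probability one can certify in time $n^{O(\ell)}$ that the distortion is at most
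\begin{align}
C\Bigl(1+\bigl(k^2/(\ell n)\bigr)^{1/4}\Bigr). \label{distortion}
\end{align}

\subsection{Selecting the Sparsest Output}\label{sec-select}

The algorithm of Theorem \ref{thm-exact} produces a list of nonzero vectors in $W$ and returns one with the fewest nonzero entries. It is enough that the list contain a multiple of $v$. Indeed, suppose that $av+Gx$ has fewer than $n-k$ nonzero entries, so that it vanishes on a set $Z$ of size $k+1$. Almost surely, for every such $Z$, the matrix $G_Z$ is injective, and $[v_Z,G_Z]$ is invertible unless $v_Z=0$. In either case $x=0$.

\subsection{Discussion}

We first compare our results with the work that followed \cite{DH}. Barak, Kelner, and Steurer \cite{BKS} used sums of squares to recover $v$ when $s\le c\min(n,n^2/k^2)$. Hopkins et al.\ \cite{HSSS} gave a fast spectral method for $s\le cn$ and $k\le\sqrt n/\mathrm{polylog}\,n$. Mao and Wein \cite{MW} identified the scale $n^{3/2}/k$. They showed that a variant of this method estimates a Bernoulli--Gaussian vector, and recovers a Bernoulli--Rademacher vector exactly, when $sk\le n^{3/2}/\mathrm{polylog}\,n$ and $k\le n/\mathrm{polylog}\,n$. They also treat fixed vectors under conditions on their norms. Theorem \ref{thm-exact} removes these logarithmic factors and is exact for every sparse vector.

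The closest result to Theorem \ref{thm-cert} is due to Diakonikolas, Hopkins, Pensia, and Tiegel \cite{DHPT}. Their certificates take time $n^{O(1/\alpha)}$ and apply when $sk^{1+\alpha}\le n^{3/2}/\mathrm{polylog}\,n$. They pose the problem of a three-way tradeoff among dimension, distortion, and time, which \eqref{distortion} provides.

Beyond polynomial time, Guruswami, Hsieh, and Raghavendra \cite{GHR} obtained certification and recovery in time $\exp(\tilde O(k^2/n))$. For sparse PCA, which corresponds to $k\asymp n$, time $\exp(\tilde O(s^2/n))$ is known, as is polynomial time for $s\le c\sqrt n$ \cite{DKWB,DM,dKNS}. The law \eqref{law} joins these two ends. At $k=n^{3/4}$ and $s=n^{7/8}$, for instance, it gives time $\exp(\tilde O(n^{1/4}))$, where \cite{GHR} gives $\exp(\tilde O(n^{1/2}))$.

We next give evidence that the law is optimal. Let $v$ have i.i.d.\ entries with distribution $\nu$, and let $O$ be a uniformly random orthogonal matrix of order $k+1$. Define $\mathrm{Adv}_D$ as the supremum of $\E\,p([v,G]O)$ over polynomials $p$ of degree at most $D$ that have second moment $1$ on a standard Gaussian $n\times(k+1)$ matrix. Boundedness of $\mathrm{Adv}_D$ is the usual criterion for the failure of degree-$D$ tests to detect $v$.

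\begin{proposition}\label{prop-lower}
Let $k<n$. Then $\mathrm{Adv}_D\le2$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\nu=(1-\rho)\delta_0+\rho N(0,1/\rho)$ and $D\le c\rho^2k^2/n$, where $c$ is universal.
\item[(b)] $\nu$ is symmetric and compactly supported, with second moment $1$ and fourth moment $3$, and $D\le c_\nu\sqrt{k^3/n}$.
\end{enumerate}
\end{proposition}

This is a short consequence of a formula in \cite{MW}, and (a) is their lower bound with the dependence on $D$ made explicit. Since $\rho^2k^2/n=s^2k^2/n^3$, the degree in (a) matches the level in \eqref{law} up to a constant when $k\le n/2$. For every $\rho\in(1/3,1)$, there is a distribution as in (b) that has mass $1-\rho$ at zero and is otherwise continuous. At $k=\sqrt n$ it defeats tests of degree $c_\nu n^{1/4}$, so we do not expect \eqref{law} to extend past $s=n/3$. These bounds concern polynomials only. For example, lattice reduction does better when the entries of $v$ are suitably discrete \cite{DK,ZSWB}. We prove no matching lower bound for $n-k=o(n)$, and we leave open the law for $s>n/3$.

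Several ingredients of the proofs come from earlier work. The quadratic form in Section \ref{sec-null} is of Kikuchi type \cite{WEM}, and the clipping of inner products follows covariance thresholding \cite{DM}. Logarithm-free bounds for other matrices of this type were obtained by trace and Fock-space methods \cite{KX,BKM,BKNPW}. We instead smooth the optimizer of the semidefinite program. This step is related to the use of matrix entropy in \cite{LRS} and of resampling in \cite{HKPRSS}. The Efron--Stein decomposition is used, in a different way, in \cite{DHPT}. In the algorithm, the enumeration of sparse sign vectors comes from \cite{DKWB}, sinusoidal test functions from non-Gaussian component analysis \cite{BKSSM}, and the final rounding by \eqref{lp} from \cite{BKS}.

\subsection{Notation}

The norm $\|\cdot\|$ is the Euclidean norm of a vector or the operator norm of a matrix. For a matrix-valued function, $\|\nabla\psi\|^2$ is the sum of the squares of all first partial derivatives of all entries. The matrix $A_I$ consists of the rows of $A$ indexed by $I$. We write $w_T=\prod_{i\in T}w_i$ and $U-i=U\setminus\{i\}$.

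The rows of $G$ are $g_i$. We set $y_i=\sqrt k\,g_i/\|g_i\|$, and $Y$ is the matrix with rows $y_i$. Expectation over $g_i$ alone is $\E_i$, and $Q_i=\mathrm{Id}-\E_i$. Constants $c,C$ may change from line to line, and are universal unless stated otherwise.

\section{Proofs}

We use the following standard facts \cite{L,V}: Gaussian concentration, the Gaussian Poincar\'e and logarithmic Sobolev inequalities, and the bounds $\sqrt n\pm(\sqrt k+t)$ on the singular values of $G$, which fail with probability at most $2e^{-t^2/2}$. On the sphere of radius $\sqrt k$ in $\R^k$, with $k\ge2$, a centered $L$-Lipschitz function is subgaussian with constant $CL$, and
\begin{align}
\Var F\le2\,\E\|\nabla F\|^2. \label{poincare}
\end{align}
Since the $y_i$ are independent and subgaussian, the usual net argument gives, for each fixed set $I$,
\begin{align}
\E\exp(c\|Y_I\|^2)\le\exp(C(k+|I|)). \label{mgf}
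\end{align}

\subsection{Scaling Without a Sparse Vector}\label{sec-null}

This section proves Theorem \ref{thm-cert}. The difficulty is that the optimal pseudo-expectation depends on $G$ in an unknown way. We show that after a slight smoothing, the square root of its moment matrix depends only weakly on a typical row. We can then average over rows almost as if it were independent of them. The first lemma provides the smoothing.

\begin{lemma}\label{lem-smooth}
Let $M(G)$ be a measurable family of positive semidefinite $N\times N$ matrices of trace one. Put $M_t(G)=\E_Z\,M(e^{-t}G+\sqrt{1-e^{-2t}}Z)$, where $Z$ is an independent copy of $G$. For every $\eta>0$ there is $t\in(0,\eta]$ such that $\sqrt{M_t}$ is smooth and
\[
\E\|\nabla\sqrt{M_t}\|^2\le\frac{\log N}{4\eta}.
\]
\end{lemma}

\begin{proof}
For $t>0$ the function $M_t$ is smooth with bounded derivatives. Its kernel consists of the vectors that $M$ annihilates almost everywhere, so it does not depend on $G$ or $t$. After restricting to the orthogonal complement, $M_t$ is positive definite and $\sqrt{M_t}$ is smooth.

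Fix $\sigma>0$ and let $A=M_t+\sigma I$. Since $A$ solves the Ornstein--Uhlenbeck equation, Gaussian integration by parts gives
\[
-\frac{d}{dt}\,\E\tr(A\log A)=\sum_\partial\E\tr(\partial A\;\partial\log A),
\]
where $\partial$ runs over the partial derivatives in the entries of $G$. In an eigenbasis of $A$, with eigenvalues $\mu_p$,
\[
\tr(\partial A\;\partial\log A)=\sum_{p,q}(\partial A)_{pq}^2\frac{\log\mu_p-\log\mu_q}{\mu_p-\mu_q}
\ge\sum_{p,q}\frac{4(\partial A)_{pq}^2}{(\sqrt{\mu_p}+\sqrt{\mu_q})^2}=4\|\partial\sqrt A\|_F^2.
\]
The quotient is read as $1/\mu_p$ when $\mu_p=\mu_q$, and the inequality is Cauchy--Schwarz for $\int_{\mu_q}^{\mu_p}x^{-1/2}dx$. As $\sigma\to0$, the values of $\tr(A\log A)$ are confined to an interval of length $\log N+o(1)$. Integration in $t$ and Fatou's lemma give $4\int_0^\eta\E\|\nabla\sqrt{M_t}\|^2dt\le\log N$.
\end{proof}

The second lemma limits how well a function can align itself with all the rows at once. It is important that the gradient term is not multiplied by $k$.

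\begin{lemma}\label{lem-rows}
If $\phi(G)\in\R^k$ is smooth and bounded, then
\[
\sum_i\E\ip{y_i}{Q_i\phi}^2\le C\bigl(k\,\E\|\phi\|^2+\E\|\nabla\phi\|^2\bigr).
\]
\end{lemma}

\begin{proof}
Write $\phi=\sum_I\phi_I$, where $\phi_I$ collects the terms of the Hermite expansion that involve exactly the rows in $I$. Then $Q_i\phi=\sum_{I\ni i}\phi_I$. Two distinct sets $I,I'$ containing $i$ differ in some row $j\ne i$. Averaging over $g_j$ shows that $\ip{y_i}{\phi_I}$ and $\ip{y_i}{\phi_{I'}}$ are orthogonal. The left side therefore equals $\sum_I\E\|Y_I\phi_I\|^2$.

Apply the entropy inequality $\E[Fp]\le\mathrm{Ent}(p)+(\E p)\log\E e^F$ with $F=c\|Y_I\|^2$ and $p=\|\phi_I\|^2$. By the logarithmic Sobolev inequality and \eqref{mgf},
\[
c\,\E\|Y_I\phi_I\|^2\le2\,\E\|\nabla\phi_I\|^2+C(k+|I|)\,\E\|\phi_I\|^2.
\]
Every term of $\phi_I$ has degree at least $|I|$, so $|I|\,\E\|\phi_I\|^2\le\E\|\nabla\phi_I\|^2$. Summing over $I$ completes the proof.
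\end{proof}

The third lemma handles two functions, each of which depends on the other's row. For a random vector $a$, write $\Var a=\E\|a-\E a\|^2$.

\begin{lemma}\label{lem-swap}
Let $g,g'$ be i.i.d. Suppose that $F_i(g)\in\R^k$ are finitely many centered vectors with $\E(\sum_i\ip{F_i}{c_i})^2\le\Gamma\sum_i\|c_i\|^2$ for all $c_i\in\R^k$. Then for square-integrable $\R^k$-valued functions $a,b$,
\[
\E\sum_i\ip{F_i(g)}{a(g')}\ip{F_i(g')}{b(g)}\le\frac\Gamma2(\Var a+\Var b).
\]
\end{lemma}

\begin{proof}
The left side equals $\sum_{i,p,q}\E[F_{ip}b_q]\,\E[F_{iq}a_p]$. By duality, the hypothesis gives $\sum_{i,p}(\E F_{ip}b_q)^2\le\Gamma\Var b_q$, and likewise for $a_p$. Now use $2xy\le x^2+y^2$.
\end{proof}

We will apply Lemmas \ref{lem-rows} and \ref{lem-swap} to matrices with $k$ rows by summing over their columns.

\begin{proof}[Proof of Theorem \ref{thm-cert}]
Let $\eta$ be a small constant, let $\delta=\eta^4$, and take $n$ large in terms of $\eta$.

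\medskip\noindent\emph{Step 1: Reductions.}
For a normalized pseudo-expectation on $\R^k$, with vector variable $u$, define the seminorm $|G|_{\pE}=(\pE\sum_iw_i\ip{g_i}u^2)^{1/2}$. Let $\val(G)$ be its maximum over the compact convex set of all such $\pE$ of level $\ell$. Then $\val$ is a seminorm bounded by $\|G\|$, and so it is $1$-Lipschitz. We will prove
\begin{align}
\E\val(G)\le\sqrt n\,\bigl(\sqrt{\beta(\rho)}+C\eta^{1/32}\bigr). \label{goal}
\end{align}
Outside an event of probability $3e^{-\eta^2n/2}$, we have $\val(G)\le\E\val(G)+\eta\sqrt n$ and $\sigma_{\min}(G)\ge(1-2\eta)\sqrt n$. The theorem then follows from the substitution $z=Gu$, once $\eta$ is small in terms of $\eps$.

Appending columns to $G$ or lowering $\ell$ cannot decrease $\val$. In proving \eqref{goal}, we may thus replace $k$ by $\max(k,\lceil n^{1/4}\rceil)$, which preserves the hypotheses, and then replace $\ell$ by $\lceil s^2k^2/(\eta^2n^3)\rceil$. Set $\Lambda=\ell n^2/s$. We now have $\ell<s$ and
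\begin{align}
n^{1/4}\le k\le\eta^4n,\qquad \ell-1\le\eta^6s,\qquad \ell n=\rho\Lambda,\qquad k\sqrt{\ell n}\le\eta\Lambda. \label{params}
\end{align}
Also $\ell-1\le r$, where $r=k^2/(\eta^2n)\le n$, and $r\log(en/r)\le4r^{3/4}n^{1/4}\le4\sqrt\eta\,k$. Hence
\begin{align}
k\binom n\ell\le k\binom n{\ell+1}\le kn^2(en/r)^r\le e^k. \label{count}
\end{align}

Below, $T$ ranges over subsets of $\{1,\dots,n\}$ of size $\ell$, and $U$ over subsets of size $\ell+1$. Induction from the constraint $\sum_iw_i=s$ shows that, inside a pseudo-expectation,
\begin{align}
\sum_{J\supseteq I,\ |J|=j}w_J=\binom{s-|I|}{j-|I|}w_I\qquad(|I|\le j\le\ell+1). \label{slice}
\end{align}
In particular, the \emph{moment matrix} with $k\times k$ blocks $\binom s\ell^{-1}\pE[w_Tw_{T'}uu^t]$ is positive semidefinite and has trace one.

\medskip\noindent\emph{Step 2: Smoothing the optimizer.}
Choose a maximizer $\pE^0_G$ for $\val(G)$, measurably in $G$. Apply Lemma \ref{lem-smooth} to its moment matrix. With the resulting $t$, put $G'=e^{-t}G+\sqrt{1-e^{-2t}}Z$ and $\pE_G=\E_Z\pE^0_{G'}$. This is again a normalized pseudo-expectation. Let $\psi(G)$ be the square root of its moment matrix, and let $\psi_T$ be the block of $k$ rows indexed by $T$. Then
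\begin{align}
\psi_T\psi_{T'}^t=\binom s\ell^{-1}\pE_G[w_Tw_{T'}uu^t],\qquad
\|\psi\|_F=1,\qquad
\sum_i\E\|Q_i\psi\|_F^2\le\E\|\nabla\psi\|^2\le\frac k\eta, \label{psi}
\end{align}
by the Poincar\'e inequality and \eqref{count}. Write $\bE=\E\,\pE_G$, and set
\[
z=Yu,\qquad x_i=w_iz_i,\qquad \theta=\frac1n\,\bE\sum_iw_iz_i^2.
\]
We have $\pE_G\|x\|^2\le\|Y\|^2$, so $0\le\theta\le C$.

The triangle inequality gives $\val(G')\le|G|_{\pE^0_{G'}}+\|G-G'\|$. The matrix $G'$ is standard Gaussian, and the entries of $G-G'$ are i.i.d.\ Gaussian with variance at most $2\eta$. Moreover $\E\max_i(\|g_i\|^2/k-1)^2\to0$, because $k\ge n^{1/4}$. Therefore
\[
\E\val(G)\le\Bigl(\bE\sum_iw_i\ip{g_i}u^2\Bigr)^{1/2}+C\sqrt{\eta n}\le\sqrt{n\theta}+C\sqrt{\eta n}.
\]
So \eqref{goal} will follow from
\begin{align}
\theta^2\le2\rho-3\rho^2+2\rho\theta+C\eta^{1/8}, \label{quadratic}
\end{align}
which says that $(\theta-\rho)^2\le2\rho(1-\rho)+C\eta^{1/8}$.

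\medskip\noindent\emph{Step 3: Clipping the Gram matrix.}
Let $h=\eta^{-1/4}$, and let $f$ clip a real number to $[-h\sqrt k,h\sqrt k]$. Define $K_{ij}=f(\ip{y_i}{y_j})$ for $i\ne j$ and $K_{ii}=0$. Define $R$ by $YY^t=kI+K+R$. By \eqref{mgf}, \eqref{count}, and union bounds, outside an event of probability $3e^{-k}$,
\begin{align}
\|Y\|^2\le C_0n,\qquad \Delta:=\max_U\|Y_U\|^2\le Ck,\qquad \max_{|J|\le C_0n/h^2}\|Y_J\|^2\le C(k+n/h). \label{norms}
\end{align}
All three quantities are always at most $nk$. The exceptional event thus contributes a negligible amount to their moments. We claim that
\begin{align}
(\E\|R\|^4)^{1/4}\le C\eta^{1/8}n. \label{R}
\end{align}

For a set $I$, let $R^I$ keep the entries of $R$ in $I\times I^c$ and set the rest to zero. Then $R$ is four times the average of $R^I$ over all $I$, so it suffices to bound $R^I$. Condition on $Y_{I^c}$. The rows of $R^I$ indexed by $I$ are then independent. The inner product of such a row with a unit vector $q$ is the value at $y=y_i$ of the odd function
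\[
y\mapsto\sum_{j\notin I}q_j\bigl(\ip y{y_j}-f(\ip y{y_j})\bigr).
\]
Its gradient is $\sum_{j\in J}q_jy_j$, where $J=\{j\notin I:|\ip y{y_j}|>h\sqrt k\}$. For $\|y\|\le\sqrt k$ we have $|J|\le\|Y_{I^c}\|^2/h^2$. The function is therefore $L$-Lipschitz on this ball, where $L$ is the largest $\|Y_J\|$ over subsets of $I^c$ of at most that size. So the rows are subgaussian with constant $CL$, and the conditional fourth moment of $\|R^I\|$ is at most $CL^4n^2$. Now \eqref{norms} gives \eqref{R}.

\medskip\noindent\emph{Step 4: A quadratic form that is large if $\theta$ is large.}
Consider arrays of random row vectors indexed by pairs $(U,i)$ with $i\in U$. Give them the inner product $\ip\zeta{\zeta'}=\E\sum_{U,i}\zeta_{U,i}\cdot\zeta'_{U,i}$ and the associated norm. Define an array $\zeta$ and a symmetric operator $B$ by
\[
\zeta_{U,i}=y_i^t\psi_{U-i},\qquad (B\zeta)_{U,i}=\sum_{j\in U-i}K_{ij}\zeta_{U,j}.
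\]
Note that $\|\zeta\|^2\le\E\|Y\|^2\le Cn$. For $i\ne j$ we have $w_{U-i}w_{U-j}=w_U$. Hence \eqref{psi} and \eqref{slice} give
\[
\ip\zeta{B\zeta}=\kappa\,\bE\,x^tKx,\qquad
\kappa=\frac{\binom{s-2}{\ell-1}}{\binom s\ell}=\frac{\ell(s-\ell)}{s(s-1)}\in\Bigl[(1-\eta)\frac\ell s,\ \frac\ell s\Bigr].
\]
By Cauchy--Schwarz, $\bE\|Y^tx\|^2\ge(\bE\ip u{Y^tx})^2=n^2\theta^2$. By \eqref{R}, $\bE\,x^t(kI+R)x\le\E(k+\|R\|)\|Y\|^2\le C\eta^{1/8}n^2$. Thus
\begin{align}
\ip\zeta{B\zeta}\ge(\theta^2-C\eta^{1/8})\Lambda. \label{lower}
\end{align}

\medskip\noindent\emph{Step 5: Averaging out one row.}
Put $a_{U,i}=\E_i\psi_{U-i}$, abbreviated to $a_i$ when $U$ is understood. For every $G$, Jensen's inequality gives
\begin{align}
\sum_{U,i}\|a_{U,i}\|_F^2\le\sum_i\E_i\|\psi\|_F^2=n. \label{asum}
\end{align}
Split $\zeta=\zeta^0+\zeta^1$, where $\zeta^0_{U,i}=y_i^ta_{U,i}$ and $\zeta^1_{U,i}=y_i^tQ_i\psi_{U-i}$. By \eqref{asum} and Lemma \ref{lem-rows},
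\begin{align}
\|\zeta^0\|^2\le n,\qquad \|\zeta^1\|^2\le Ck/\eta. \label{zeta}
\end{align}
We have $\ip\zeta{B\zeta}-\ip{\zeta^0}{B\zeta^0}=\ip{\zeta^1}{B\zeta+B\zeta^0}$, so we need bounds on $B\zeta$ and $B\zeta^0$.

Expand $\|B\zeta\|^2$ as a sum over $U$, $i\in U$, and $j,j'\in U-i$. The terms with $j=j'$ contribute at most $h^2k\ell\|\zeta\|^2$. The other terms occur only if $\ell\ge2$. By \eqref{slice}, they contribute
\[
\frac{\binom{s-3}{\ell-2}}{\binom s\ell}\,\bE\sum_iw_i\Bigl((Kx)_i^2-\sum_jK_{ij}^2x_j^2\Bigr)
\le\frac{\ell^2}{s^2}\,\bE\|Kx\|^2\le\frac{\ell^2}{s^2}\,\E\|K\|^2\|Y\|^2\le\frac{C\Lambda^2}n.
\]
Here we used that $w_ix_j^2$ and $(1-w_i)(Kx)_i^2$ are squares of polynomials of degree $2$ in $w$. Therefore
\begin{align}
\|B\zeta\|^2\le C(h^2k\ell n+\Lambda^2/n). \label{Bzeta}
\end{align}

To treat $B\zeta^0$, let $y,y'$ be independent and uniform on the sphere of radius $\sqrt k$. Put $\xi=\ip y{y'}$ and $\lambda=\E[\xi f(\xi)]/k\in[0,1]$. By rotation invariance, the vector $F_i(y)=f(\ip{y_i}y)\,y-\lambda y_i$ has mean zero in $y$. We have
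\begin{align}
(B\zeta^0)_{U,i}=\sum_{j\in U-i}F_i(y_j)^ta_j+\lambda y_i^t\sum_{j\in U}a_j-\lambda\zeta^0_{U,i}. \label{three}
\end{align}
By \eqref{asum}, the second array has squared norm at most $(\ell+1)n\,\E\Delta$, and the third at most $n$. Expand the squared norm of the first as a sum over $j,j'$. Since $a_j$ does not depend on $g_j$, we have $\E_j\|F_i(y_j)^ta_j\|^2\le h^2k\|a_j\|_F^2$. So the terms with $j=j'$ contribute at most $h^2k\ell n$.

For $j\ne j'$, let $I=U\setminus\{j,j'\}$ and condition on all rows other than $j,j'$. We check that $(F_i)_{i\in I}$ satisfies the hypothesis of Lemma \ref{lem-swap}. The gradient of $\sum_{i\in I}\ip{F_i(y)}{c_i}$ is
\[
\sum_{i\in I}f'(\ip{y_i}y)\ip{c_i}y\,y_i+\sum_{i\in I}f(\ip{y_i}y)\,c_i.
\]
The first sum has mean square at most $\|Y_I\|^2\sum_i\|c_i\|^2$, because $|f'|\le1$. The second sum is odd in $y$, and \eqref{poincare} applied to each of its coordinates bounds its mean square by $2\|Y_I\|^2\sum_i\|c_i\|^2$. One more use of \eqref{poincare} shows that we may take $\Gamma=12\|Y_I\|^2$. Under the conditioning, $\Gamma$ is constant, $a_j$ is a function of $g_{j'}$, and $a_{j'}$ is a function of $g_j$. Lemma \ref{lem-swap} yields
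\[
\E\sum_{i\in I}\bigl(F_i(y_j)^ta_j\bigr)\cdot\bigl(F_i(y_{j'})^ta_{j'}\bigr)\le6\,\E\,\Delta\bigl(\|a_j\|_F^2+\|a_{j'}\|_F^2\bigr).
\]
By \eqref{asum}, the sum over $U,j,j'$ is at most $12\ell n\,\E\Delta$. Altogether, \eqref{three} gives $\|B\zeta^0\|^2\le Ch^2k\ell n$. Combining this with \eqref{zeta}, \eqref{Bzeta}, and \eqref{params}, we obtain
\begin{align}
|\ip\zeta{B\zeta}-\ip{\zeta^0}{B\zeta^0}|\le\frac C{\sqrt\eta}\Bigl(hk\sqrt{\ell n}+\Lambda\sqrt{k/n}\Bigr)\le C\eta^{1/4}\Lambda. \label{replace}
\end{align}

\medskip\noindent\emph{Step 6: The main term.}
Let $\sum'$ denote the sum over $U$ and ordered pairs $i\ne j$ in $U$, so that
\[
\ip{\zeta^0}{B\zeta^0}=\E{\sum}'K_{ij}\,(y_i^ta_i)\cdot(y_j^ta_j).
\]
In each term, we condition on all rows other than $i,j$ and treat one column at a time. Write $y=y_i$ and $y'=y_j$. Let $a=a(g_j)$ and $b=b(g_i)$ be the columns of $a_i$ and $a_j$ under consideration.

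First we replace $f(\xi)$ by $\lambda\xi$. The remainder $f(\xi)-\lambda\xi$ is odd and orthogonal to $\xi$. Its mean square is at most $\E(f(\xi)-\xi)^2\le\E\xi^4/(h^2k)\le3k/h^2$. The integral operator with this kernel acts as a scalar on each space of spherical harmonics, and vanishes in degrees $0$, $1$, and $2$. Each remaining space has dimension at least $ck^3$. Comparison with the Hilbert--Schmidt norm shows that the operator norm is at most $C/(hk)$. Writing $\ip ya\ip{y'}b=\sum_{p,q}(y_pb_q)(y'_qa_p)$, where $p,q$ index coordinates, we get
\[
\bigl|\E(f(\xi)-\lambda\xi)\ip ya\ip{y'}b\bigr|\le\frac Ch\,\E(\|a\|^2+\|b\|^2).
\]
By \eqref{asum}, these errors total at most $C\ell n/h\le C\eta^{1/4}\Lambda$.

For the linear kernel, let $A=yy^t-I$ and $A'=y'y'^t-I$. Then
\[
\xi\ip ya\ip{y'}b=\ip{Aa}{A'b}+\ip ya\ip yb+\ip{y'}a\ip{y'}b-\ip ab.
\]
For symmetric $S$ one has $\E(y^tSy)^2=\frac k{k+2}((\tr S)^2+2\|S\|_F^2)$, so $\Var(y^tSy)\le2\|S\|_F^2$. Thus Lemma \ref{lem-swap} applies to the rows of $A$ with $\Gamma=2$. Since $a$ and $b$ are conditionally independent, it gives
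\[
\E\ip{Aa}{A'b}\le\Var a+\Var b\le\E\bigl(\|a\|^2+\|b\|^2-2\ip ab\bigr).
\]
Summing over all terms, we find
\begin{align}
\ip{\zeta^0}{B\zeta^0}\le\lambda\,(2\ell n-3\Sigma_1+2\Sigma_2)+C\eta^{1/4}\Lambda, \label{main}
\end{align}
where $\Sigma_1=\E\sum'\tr(a_ia_j^t)$ and $\Sigma_2=\E\sum'(y_i^ta_i)\cdot(y_i^ta_j)$.

Let $\Sigma_1^*$ and $\Sigma_2^*$ be the same sums with $\psi_{U-i},\psi_{U-j}$ in place of $a_i,a_j$. By \eqref{psi}, \eqref{slice}, and \eqref{params},
\[
\Sigma_1^*=\kappa s(s-1)=\ell(s-\ell)\ge(\rho^2-\eta)\Lambda,\qquad
\Sigma_2^*=\kappa(s-1)n\theta\le\rho\theta\Lambda.
\]
By Cauchy--Schwarz and \eqref{psi}, $|\Sigma_1^*-\Sigma_1|\le2\sqrt{\ell n}\sqrt{\ell k/\eta}\le2\eta\Lambda$. Next,
\[
\Sigma_2^*-\Sigma_2=\E{\sum}'\zeta^1_{U,i}\cdot(y_i^ta_j)+\E{\sum}'\zeta_{U,i}\cdot(y_i^tQ_j\psi_{U-j}).
\]
Jensen's inequality and \eqref{slice} give
\[
\E{\sum}'\|y_i^ta_j\|^2\le n\,\E\sum_T\sum_{i\in T}\|y_i^t\psi_T\|^2=\theta\Lambda.
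\]
By \eqref{psi}, \eqref{norms}, and the bound $\|Q_j\psi\|_F\le2$ on the exceptional event,
\[
\E{\sum}'\|y_i^tQ_j\psi_{U-j}\|^2\le\E\,\Delta\sum_j\|Q_j\psi\|_F^2\le Ck^2/\eta.
\]
Hence
\[
|\Sigma_2^*-\Sigma_2|\le\sqrt\ell\,\|\zeta^1\|\sqrt{\theta\Lambda}+C\sqrt\ell\,\|\zeta\|\,k/\sqrt\eta\le C\sqrt\eta\,\Lambda.
\]
We insert these estimates in \eqref{main}. Since $0\le\lambda\le1$ and $2\rho-3\rho^2\ge0$,
\[
\ip{\zeta^0}{B\zeta^0}\le(2\rho-3\rho^2+2\rho\theta+C\eta^{1/4})\Lambda.
\]
Together with \eqref{lower} and \eqref{replace}, this proves \eqref{quadratic}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-exact}}

Apart from one case of exhaustive search, the algorithm solves \eqref{lp} for a list of vectors $b$. We begin with a deterministic condition for success. Let $S$ be the support of $v$. For $\ip bv>0$, define
\[
d(b)=\sign(v)-\frac{\|v\|_1}{\ip bv}\,b.
\]

\begin{lemma}\label{lem-lp}
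If $|\ip{d(b)}{\tilde z}|<\|\tilde z_{S^c}\|_1$ for all nonzero $\tilde z\in W_0$, then $v/\ip bv$ is the unique solution of \eqref{lp}.
\end{lemma}

\begin{proof}
A feasible point has the form $z=av+\tilde z$, with $\tilde z\in W_0$ and $a=(1-\ip b{\tilde z})/\ip bv$. Then
\[
\|z\|_1\ge\ip{\sign(v)}z+\|\tilde z_{S^c}\|_1=\frac{\|v\|_1}{\ip bv}+\ip{d(b)}{\tilde z}+\|\tilde z_{S^c}\|_1.
\]
This exceeds $\|v\|_1/\ip bv$ unless $\tilde z=0$.
\end{proof}

When $k$ is proportional to $n$, a suitable $b$ can be found by enumeration. We use the Gaussian form of the Kashin--Garnaev--Gluskin theorem \cite[Chapters 9 and 10]{FR}: for a standard Gaussian $p\times N$ matrix with $p<N$, with probability at least $1-2e^{-cp}$, every $z$ in its kernel satisfies
\begin{align}
\|z\|_2\le C\sqrt{\log(eN/p)/p}\;\|z\|_1. \label{kgg}
\end{align}

\begin{lemma}\label{lem-large}
Let $\|v\|_0\le s\le m/2$, and let $r=\min(\|v\|_0,\lceil C_1s^2/m_*\rceil)$ for a large universal constant $C_1$. Let $b$ equal $\sign(v)$ on $r$ entries where $|v_i|$ is largest, and zero elsewhere. With probability at least $1-Ce^{-cm}$, the unique solution of \eqref{lp} is $v/\ip bv$.
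\end{lemma}

\begin{proof}
Put $s_0=\|v\|_0$ and $d=d(b)$. The vector $d$ is supported on $S$. Since $1\le\|v\|_1/\ip bv\le s_0/r$,
\[
\|d\|^2\le(s_0-r)+r(s_0/r-1)^2=s_0(s_0-r)/r\le m_*/C_1.
\]
The subspace $W_0$ is distributed as the kernel of a standard Gaussian $m\times n$ matrix $\Phi$. Let $\Phi_1$ and $\Phi_2$ consist of the columns of $\Phi$ in $S$ and $S^c$. Except with probability $2e^{-cm}$, we have $\sigma_{\min}(\Phi_1)\ge c\sqrt m$. Condition on such a $\Phi_1$, and choose $q$ with $\Phi_1^tq=d_S$ and $\|q\|\le C\|d\|/\sqrt m$. Then $\Phi_2^tq=\|q\|\xi$ for a standard Gaussian vector $\xi$, and
\[
\ip d{\tilde z}=-\|q\|\,\ip\xi{\tilde z_{S^c}}\quad\text{for all }\tilde z\in\ker\Phi.
\]

The vector $\tilde z_{S^c}$ is annihilated by $\Phi_2$ followed by projection onto $\mathrm{range}(\Phi_1)^\perp$. This composition is a standard Gaussian $(m-s_0)\times(n-s_0)$ matrix. So \eqref{kgg} gives $\|\tilde z_{S^c}\|_2\le C\|\tilde z_{S^c}\|_1/\sqrt{m_*}$ for all $\tilde z\in\ker\Phi$.

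Clip the entries of $\xi$ at $t=\sqrt{2\log(en/m)}$, and let $\xi'$ be the remainder. Then $\E\|\xi'\|^2\le ne^{-t^2/2}\le m$. By Gaussian concentration, $\|\xi'\|\le2\sqrt m$ except with probability $e^{-m/2}$. On these events,
\[
|\ip d{\tilde z}|\le\frac{C\|d\|}{\sqrt m}\bigl(t\|\tilde z_{S^c}\|_1+2\sqrt m\,\|\tilde z_{S^c}\|_2\bigr)\le\frac{C\|d\|}{\sqrt{m_*}}\|\tilde z_{S^c}\|_1\le\frac12\|\tilde z_{S^c}\|_1,
\]
provided that $C_1$ is large. As $\Phi_1$ is injective, $\tilde z_{S^c}\ne0$ when $\tilde z\ne0$. Lemma \ref{lem-lp} applies.
\end{proof}

When $k$ is a small fraction of $n$, the semidefinite program will supply a vector $z_0$ with a constant component along $v$. The next lemma turns any such vector into a suitable $b$. Let $P_W$ be the orthogonal projector onto $W$, and let $\sin$ act entrywise.

\begin{lemma}\label{lem-boost}
There is a universal $c_1>0$ with the following property. Let $\omega\ge1$, $\|v\|_0\le n/3$, and $\|v\|=\sqrt n$. There is $\delta>0$, depending only on $\omega$, such that for $k\le\delta n$ and large $n$ the following holds with probability at least $1-e^{-\delta n}$. For every $z_0=av+Gx$ with $\|z_0\|=\sqrt n$ and $\omega|a|\ge6$, every $(c_1/2)$-net of the unit sphere of $\mathrm{span}\{z_0,P_W\sin(\omega z_0)\}$ contains a vector $b$ for which $v/\ip bv$ is the unique solution of \eqref{lp}.
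\end{lemma}

\begin{proof}
Let $b_0=v/\sqrt n$. We first show that every unit vector $b$ with $\|b-b_0\|\le c_1$ succeeds. The fixed vector $d(b_0)$ is an orthogonal projection of $\sign(v)$, so its norm is at most $\sqrt n$. For small $\delta$, except with probability $Ce^{-cn}$,
\[
\|G\|\le2\sqrt n,\qquad\|G^td(b_0)\|\le c_1n,\qquad\|G_{S^c}x'\|_1\ge c_0n\|x'\|\text{ for all }x'.
\]
The last bound, with $c_0$ universal, follows from \eqref{kgg} applied to the uniformly random subspace $\mathrm{range}(G_{S^c})$ and from the bound on $\sigma_{\min}(G_{S^c})$. Since $\|d(b)-d(b_0)\|\le Cc_1\sqrt n$, we get $\|G^td(b)\|\le Cc_1n<c_0n$ for small $c_1$. So Lemma \ref{lem-lp} applies to $b$.

It remains to show that $b_0$ lies within $c_1/4$ of the stated span. Let $V=[v,G]$, and let $\sigma\le1/2$ be a constant chosen below in terms of $\omega$. For small $\delta$, we have $\|V^tV/n-I\|\le\sigma$ except with probability $Ce^{-c\sigma^2n}$. In that case $a^2+\|x\|^2\le2$. For fixed $(a,x)$ in this ball, put $p(a,x)=\frac1nV^t\sin(\omega(av+Gx))$. A Gaussian integral gives
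\[
\E\,p(a,x)=e^{-\omega^2\|x\|^2/2}\,(A_1,\ \omega A_2x),\qquad
A_1=\frac1n\sum_iv_i\sin(\omega av_i),\quad A_2=\frac1n\sum_i\cos(\omega av_i).
\]
Here $|A_1|\le1$. Also $A_2\ge1/3$, because at least two thirds of the $v_i$ vanish.

The inner product of $p(a,x)$ with a fixed unit vector is a sum of independent terms with subgaussian constants $C(1+|v_i|)/n$. It deviates from its mean by more than $\sigma$ with probability at most $2e^{-c\sigma^2n}$. When $\|V\|\le2\sqrt n$, both $p$ and its mean are $C\omega$-Lipschitz in $(a,x)$. Take a union bound over $(C\omega/\sigma)^{2k+2}$ pairs of net points. For small $\delta$, it shows that $\|p-\E p\|\le C\sigma$ on the whole ball, except with probability $Ce^{-c\sigma^2n}$.

Since $P_W\sin(\omega z_0)=V(V^tV/n)^{-1}p(a,x)$, we conclude that
\[
\bigl\|e^{\omega^2\|x\|^2/2}P_W\sin(\omega z_0)-\omega A_2z_0-(A_1-\omega aA_2)v\bigr\|\le Ce^{\omega^2}\sigma\sqrt n.
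\]
The coefficient of $v$ has absolute value at least $6/3-1=1$. It now suffices to choose $\sigma$ so that $Ce^{\omega^2}\sigma\le c_1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exact}]
Constants in this proof may depend on $\eps$. We may assume that $n$ is large and that $s\ge2$, since otherwise all supports can be tried. By Section \ref{sec-select}, we need only produce a list that contains a multiple of $v$. Let
\[
\gamma=\tfrac12\bigl(1-\beta(1/3-\eps)\bigr)>0,\qquad\omega=18/\sqrt\gamma.
\]
Let $\delta$ be small enough for Theorem \ref{thm-cert} with error $\gamma$, and for Lemma \ref{lem-boost} with this $\omega$.

Suppose first that $k>\delta n$, so that $\ell\ge\delta^2s^2/m_*$. If $s\le m/2$, solve \eqref{lp} for all nonzero $b\in\{0,\pm1\}^n$ with at most $\lceil C_1s^2/m_*\rceil$ nonzero entries. There are $n^{O(\ell)}$ of these, and Lemma \ref{lem-large} shows that one succeeds. If $s>m/2$, then $\ell\ge\delta^2s/2$. There is then time to test every set of size $s$ for a nonzero vector of $W$ supported on it.

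Now suppose that $k\le\delta n$. Consider \eqref{sdp} at level $\lceil s^2k^2/(\delta^2n^3)\rceil=O(\ell)$. Its minimum is zero. Take any feasible $\pE$ of value at most $\gamma/16$, and let $X$ be its output. Let $\bar v$ be a unit vector of $W$ orthogonal to $W_0$. Write $z=\ip z{\bar v}\bar v+\tilde z$ and $\alpha=(\bar v^tX\bar v)^{1/2}$. Through the linear map $z\mapsto\tilde z$, the functional $\pE$ induces a pseudo-expectation on $W_0$ with $\pE\|\tilde z\|^2=1-\alpha^2$. By Theorem \ref{thm-cert} and the triangle inequality,
\[
\sqrt{\gamma(1-\alpha^2)}\le\Bigl(\pE\sum_i(1-w_i)\tilde z_i^2\Bigr)^{1/2}\le\frac{\sqrt\gamma}4+\alpha.
\]
Hence $\alpha\ge\sqrt\gamma/3$. The matrix $X$ is positive semidefinite with trace one and range in $W$. So any orthonormal eigenbasis of $X$ in $W$ contains a vector $\xi$ with $|\ip\xi{\bar v}|\ge\sqrt\gamma/3$.

Scale $v$ to have norm $\sqrt n$, and write $z_0=\sqrt n\,\xi=av+Gx$. Since $\ip{z_0}{\bar v}=a\ip v{\bar v}$, we have $|a|\ge\sqrt\gamma/3$, and so $\omega|a|\ge6$. For each vector of the eigenbasis, the algorithm forms the span in Lemma \ref{lem-boost} and solves \eqref{lp} at the $O(1)$ points of a net. By that lemma, one of these $O(n)$ programs returns a multiple of $v$.
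\end{proof}

\subsection{Proof of Theorem \ref{thm-stable}}

The following lemma is deterministic, which is why the theorem holds for all $v$ at once.

\begin{lemma}\label{lem-stable}
Suppose that every level-$\ell$ pseudo-expectation on $W_0$ satisfies $\pE\sum_iw_iz_i^2\le\frac14\pE\|z\|^2$. Then for every unit vector $v$, every minimizer of \eqref{sdp} satisfies $\|X-vv^t\|_F\le7\|v-v_{[s]}\|$.
\end{lemma}

\begin{proof}
Let $S$ index $s$ largest entries of $v$ in absolute value, and let $\tau=\|v_{S^c}\|$. Since $\|X-vv^t\|_F^2\le2(1-v^tXv)\le2$, we may assume that $\tau\le1/4$. The hypothesis, applied to evaluations, gives $\|\tilde z_S\|^2\le\frac14\|\tilde z\|^2$ for all $\tilde z\in W_0$. In particular $v\notin W_0$. So each $z\in W$ equals $av+\tilde z$, where $a\in\R$ and $\tilde z\in W_0$ are linear in $z$.

Let $\pE$ be a minimizer. Its value is at most $\tau^2$, by comparison with evaluation at $v$ and $S$. Put $E=\pE\|\tilde z\|^2$. Both $\pE\|\tilde z_S\|^2$ and $\pE\sum_iw_i\tilde z_i^2$ are at most $E/4$. Therefore
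\[
\frac E2\le\pE\sum_{i\notin S}(1-w_i)(z_i-av_i)^2\le2\tau^2+2\tau^2\,\pE a^2\le2\tau^2+2\tau^2(2+2E).
\]
Since $\tau\le1/4$, this gives $E\le24\tau^2$. Finally, $1-v^tXv=\pE\|z-\ip zv v\|^2\le E$, so $\|X-vv^t\|_F^2\le48\tau^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
Let $\delta$ be given by Theorem \ref{thm-cert} for $\eps=1/8$. Choose $c\le\delta$ so small that $\beta(c)\le1/8$, and apply Lemma \ref{lem-stable}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-lower}}

\begin{proof}
Let $H_j$ be the orthonormal Hermite polynomials, and let $\varphi(x)=\sum_j(\E_\nu H_j)^2x^j$. Let $t$ be the inner product of two independent uniform unit vectors in $\R^{k+1}$. The formula of Mao and Wein \cite{MW} states that
\[
\mathrm{Adv}_D^2=\sum_{j\le D}\E[t^j]\cdot\bigl(\text{coefficient of }x^j\text{ in }\varphi(x)^n\bigr).
\]
The odd moments of $t$ vanish, and $\E t^{2r}\le(2r/k)^r$. Put $x_r=\sqrt{4r/k}$. The coefficient of $x^{2r}$ is at most $\varphi(x_r)^n/x_r^{2r}$, so
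\[
\mathrm{Adv}_D^2\le1+\sum_{1\le r\le D/2}2^{-r}\varphi(x_r)^n.
\]
It suffices to show that $n(\varphi(x_r)-1)\le r\log(3/2)$, for then the right side is at most $4$.

In case (a), $\nu$ is a mixture of distributions $N(0,\sigma^2)$ with $\sigma^2\in\{0,1/\rho\}$ and $\E\sigma^2=1$. The odd Hermite coefficients vanish, and $|\E_\nu H_{2j}|\le|\E(\sigma^2-1)^j|$. This is zero for $j=1$ and at most $\rho^{1-j}$ for $j\ge2$. For small $c$ we have $x_r^2\le\rho^2/2$, and so
\[
n(\varphi(x_r)-1)\le\frac{2nx_r^4}{\rho^2}=\frac{32nr^2}{\rho^2k^2}\le16cr.
\]

In case (b), $\E_\nu H_j=0$ for $1\le j\le5$. Cram\'er's inequality $|H_j(x)|\le Ce^{x^2/4}$ bounds the other coefficients by a constant that depends on $\nu$. For small $c_\nu$ we have $x_r\le1/2$, and so $n(\varphi(x_r)-1)\le C_\nu nr^3/k^3\le C_\nu c_\nu^2r$. In both cases, a small enough constant gives the required bound.
\end{proof}

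\end{document}
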